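# A power saving for $p$-adic logarithmic forms, with applications to recurrences and the $abc$ problem

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the greatest prime factor of $2^n-1$ exceeds $n^{1+\eta}$ for all large $n$, where $\eta>0$ is an absolute constant. The same holds for all Lucas and Lehmer sequences, and we obtain power savings for arbitrary binary recurrences. We also lower the exponent $1/3$ in the Stewart–Yu bound towards the $abc$ conjecture. These results follow from a power saving in the dependence on $p$ in estimates for $p$-adic logarithmic forms. It is obtained by running Baker's method with auxiliary units from a Golod–Shafarevich tower in which $p$ splits.

## 1. Introduction

Let $P(n)$ be the greatest prime factor of $n$, with $P(0)=P(\pm1)=1$. A binary recurrence of integers $u_n=a\alpha^n+b\beta^n$ is *non-degenerate* if $ab\alpha\beta\ne0$ and $\alpha/\beta$ is not a root of unity. Write $\Phi_n(x,y)$ for the homogeneous cyclotomic polynomial.

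### Previous results

The following are the best unconditional results known to me. The literature is cited from memory.

Settling a conjecture of Erdős, Stewart [S1], using Yu [Y2], proved the lower bound
$$n\exp\bigl(\log n/(104\log\log n)\bigr)$$
for the greatest prime factor of the $n$-th Lucas or Lehmer number. Bilu, Gun and Hong [BGH] gave a uniform version of the same shape. In [S3], Stewart proved this bound for $P(u_n)$ for all large $n$ if $a/b$ and $\alpha/\beta$ are multiplicatively dependent, and for almost all $n$ in general. For a general binary recurrence and all large $n$, the best bound is $n^{1/2}\exp(\log n/(104\log\log n))$ [S2].

These bounds are $n^{1+o(1)}$ and $n^{1/2+o(1)}$. For $2^n-1$, a larger exponent was known under the $abc$ conjecture (Murty–Wong), and for almost all $n$ under GRH (Murata–Pomerance).

For coprime positive integers $a+b=c$, let $R$ be the product of the primes dividing $abc$. Stewart and Yu [SY] proved in 2001 that $\log c\ll R^{1/3}(\log R)^3$. Pasten [Pa] has stronger bounds for restricted triples. I leave aside Mochizuki's claimed proof of the conjecture, which is not generally accepted.

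The common obstacle is a factor $p^{1-o(1)}$ in the known bounds for $p$-adic logarithmic forms.

### New results

In Theorems 1 and 2, $\eta>0$ is an absolute constant. All constants and thresholds in this paper are effectively computable.

**Theorem 1.**

1. Suppose that $(\alpha+\beta)^2$ and $\alpha\beta$ are non-zero integers and that $\alpha/\beta$ is not a root of unity. Then $P(\Phi_n(\alpha,\beta))>n^{1+\eta}$ for all large $n$. In particular,
$$P(2^n-1)>n^{1+\eta}\quad\text{for all large } n.$$

Now let $u_n=a\alpha^n+b\beta^n$ be a non-degenerate binary recurrence.

2. If $a/b$ and $\alpha/\beta$ are multiplicatively dependent, then $P(u_n)>n^{1+\eta}$ for all large $n$.
3. In every case, $P(u_n)>n^{1/2+\eta}$ for all large $n$.
4. In every case, $P(u_n)>n^{1+\eta}$ for all but $O(x^{1-\eta})$ integers $n\le x$.

The thresholds and the implied constant depend on the sequence.

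**Theorem 2.** All coprime positive integers with $a+b=c$ satisfy
$$\log c\ll R^{1/3-\eta}.$$

Both follow from the next theorem, in which $h$ is the absolute logarithmic height.

**Theorem 3.** There is an absolute constant $\delta\in(0,1)$ with the following property. Let $K$ be a number field of degree $d$, and let $\mathfrak p$ be a prime ideal above $p$. Let $\alpha_1,\dots,\alpha_m\in K^*$ be multiplicatively independent $\mathfrak p$-adic units, and let $b_1,\dots,b_m$ be integers, not all zero. Let
$$\xi=\alpha_1^{b_1}\cdots\alpha_m^{b_m},\qquad A_i\ge\max(1,h(\alpha_i)),\qquad B\ge\max_i(3,|b_i|,A_i).$$
Then, with $C$ depending only on $K$,
$$\operatorname{ord}_{\mathfrak p}(\xi-1)\le (Cm)^m\,\frac{\mathrm N\mathfrak p}{p^{\delta/d}}\,A_1\cdots A_m(\log B)^2 .$$
If $d=2$ and all the $\alpha_i$ have norm $1$, then $\mathrm N\mathfrak p$ may be replaced by $p$.

For example, $\operatorname{ord}_p(2^{p-1}-1)\ll p^{1-\delta}(\log p)^2$, whereas [S1] gives $p\exp(-\log p/(52\log\log p))$.

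One may take $\eta=\delta/20$. The constant $\delta$ is very small and I have not optimized it. The gain in Theorem 3 is in $p$; its dependence on $m$ and $B$ is weaker than Yu's.

### The method and its sources

Stewart's saving comes from inserting about $\log p/\log\log p$ small primes into the logarithmic form. We instead insert a group of units of rank $k\asymp\log p$. It comes from a field of bounded root discriminant, chosen so that the residue field does not grow. Each dimension saves a factor $2$, and $2^k$ is a power of $p$.

To exploit this, we must count all units of bounded size, rather than use the product of the heights of a basis. We therefore give the transcendence argument in full.

That argument uses the extrapolation and Kummer descent of Baker, Stark, van der Poorten and Yu, with a saturated lattice as in Matveev's work. Forcing primes to split in a tower is a known technique; see [HMR]. The idea that a tower can turn $\exp(c\log n/\log\log n)$ into a power of $n$ is one I recall from OpenAI's 2026 counterexample to the unit distance conjecture. I also recall unit lattices in towers being used in the subsequent sum-product construction of Bloom, Sawin, Schildkraut and Zhelezov. No result of those two works is used here.

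## 2. Notation and quoted results

For a place $w$ of a number field $M$, let $|\cdot|_w$ extend the usual absolute value on $\mathbb Q$, and put $d_w=[M_w:\mathbb Q_w]/[M:\mathbb Q]$. Thus $h(x)=\sum_w d_w\log^+|x|_w$. The projective height of a non-zero vector $(x_i)$ is $\sum_w d_w\log\max_i|x_i|_w$.

Let $v$ be the valuation on $\overline{\mathbb Q}_p$ with $v(p)=1$. If $x\neq0$ lies in a number field $M\subset\overline{\mathbb Q}_p$, Liouville's inequality says that
$$v(x)\log p\le[M:\mathbb Q]\,h(x).\tag{1}$$

The root discriminant of $E$ is $\operatorname{rd}(E)=|D_E|^{1/[E:\mathbb Q]}$. It satisfies $\operatorname{rd}(EE')\le\operatorname{rd}(E)\operatorname{rd}(E')$.

We use the following published results.

**(A) Siegel's lemma** (Bombieri–Vaaler; [BG, Theorem 2.9.19]). Consider at most $s$ homogeneous linear equations in $N\ge2Ds$ unknowns over a number field of degree $D$. If each non-zero row has projective height at most $h_0$, there is a non-zero solution $(c_i)\in\mathbb Z^N$ with $\log\max|c_i|\le h_0+\frac12\log N$.

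**(B) Logarithmic forms** (Yu [Y1], Matveev [Ma]). In the notation of Theorem 3, assuming $\xi\ne1$ instead of independence,
$$\operatorname{ord}_{\mathfrak p}(\xi-1)\le C_K^m\,\mathrm N\mathfrak p\,A_1\cdots A_m\log B.$$
At each archimedean place $w$, for any $\alpha_i\in K^*$ with $\xi\ne1$,
$$-\log|\xi-1|_w\le C_K^mA_1\cdots A_m\log B .$$

**(C) Towers** (Shafarevich, Golod–Shafarevich; [Ko, Chapters 7 and 11]). Let $\Sigma$ be a finite set of odd primes. The Galois group of the maximal pro-$2$ extension of $\mathbb Q$ unramified outside $\Sigma\cup\{\infty\}$ has generator rank $|\Sigma|$ and relation rank at most $|\Sigma|$. A non-trivial finite $2$-group of generator rank $s$ has relation rank greater than $s^2/4$.

**(D) Regulators.** Let $R_E$ be the regulator of $E$ and $w_E$ its number of roots of unity. There is an absolute $c_0>0$ such that
$$c_0\le R_E/w_E\le|D_E|.$$
The lower bound is due to Zimmert; see also [Fr]. The upper bound follows from the classical inequality
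$$2^{r_1}h_ER_E/w_E\le 2\cdot4^{-r_2}\pi^{-[E:\mathbb Q]}|D_E|\zeta_E(2)$$
[La, Chapter XVI, §1], together with $\zeta_E(2)\le\zeta(2)^{[E:\mathbb Q]}$.

**(E) Transference** [Ba]. If the non-zero vectors of a Euclidean lattice of rank $k$ have length at least $\lambda$, then its dual contains $k$ independent vectors of length at most $k/\lambda$.

## 3. The auxiliary units

For an algebraic unit $u$, put $\|u\|=\max_\sigma\bigl|\log|\sigma u|\bigr|$, where $\sigma$ runs over all complex embeddings. For a group $\mathcal V$ of units of rank $k$ in a number field, put
$$N_{\mathcal V}(X)=\#\{u\in\mathcal V:\|u\|\le X\},\qquad c(\mathcal V)=\lim_{X\to\infty}X^{-k}N_{\mathcal V}(X).$$
The limit exists because the logarithmic embedding has finite kernel and maps $\mathcal V$ onto a lattice.

**Lemma 4.** Let $E$ have degree $n$, and let $\mathcal U\subset\mathcal O_E^*$ be torsion-free of rank $k\ge1$.

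1. At most $8^n$ units of $E$ satisfy $\|u\|\le1$.
2. There are linearly independent homomorphisms $s_1,\dots,s_k:\mathcal U\to\mathbb Z$ with $|s_i(u)|\le n^28^n\|u\|$.
3. $N_{\mathcal U}(X)\ge c(\mathcal U)(X/2)^k$ for all $X>0$.
4. $(n|D_E|)^{-1}\le c(\mathcal O_E^*)\le4^n/c_0$.

*Proof.* (1) In $E\otimes\mathbb R=\mathbb R^{r_1}\times\mathbb C^{r_2}$, these units have all $n$ real coordinates in $[-e,e]$. Divide this interval into eight equal parts. Two algebraic integers in the same cell are equal, since all conjugates of their difference have modulus at most $\sqrt2e/4<1$.

(2) Applying (1) to the powers of $u$ shows that $\|u\|\ge8^{-n}$ for $u\in\mathcal U\setminus\{1\}$. Apply (E) to the lattice of vectors $(\log|u|_w)_{w\mid\infty}$.

(3) By averaging, some translate of the $\|\cdot\|$-ball of radius $X/2$ in the span of this lattice contains at least $c(\mathcal U)(X/2)^k$ lattice points. Subtract one of these points from all of them.

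(4) Let $r$ be the unit rank. The case $r=0$ is immediate from (D). Otherwise, use the coordinates $y_w=[E_w:\mathbb R]\log|u|_w$ at all but one of the infinite places. The unit lattice has covolume $R_E$, so $c(\mathcal O_E^*)=w_EV/R_E$, where $V$ is the volume of the unit ball.

This ball lies in $[-2,2]^r$ and contains $\{y\in[-1,1]^r:|\sum y_w|\le1\}$. The latter set contains a translate of each of the $r$ slices $\{y\in[0,1]^r:i\le\sum y_w\le i+1\}$. Hence $1/r\le V\le4^r$, and (D) finishes the proof. ∎

Fix $\Sigma=\{3,5,7,11,13,17,19,23\}$, and let $\Delta_0$ be the product of these primes.

**Lemma 5.** Given at most two primes outside $\Sigma$ and any $j\ge0$, there is a field of degree $2^j$ and root discriminant at most $\Delta_0$ in which those primes split completely.

*Proof.* Take the group in (C), and divide by the closed normal subgroup generated by Frobenius elements at the given primes. The quotient has a presentation with $8$ generators and at most $10$ relations. Its generator rank $s$ is at least $6$, and its relation rank is at most $s+2<s^2/4$. It is therefore infinite, and so has an open normal subgroup of index $2^j$.

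The given primes split completely in the corresponding field. That field is unramified at all primes outside $\Sigma$ and tamely ramified at those in $\Sigma$. Hence its root discriminant is at most $\Delta_0$. ∎

The essential point is that $\Delta_0$ does not depend on the primes required to split.

**Proposition 6.** There is an absolute constant $\rho\ge1$ with the following property. Let $K$ have degree $d$, let $\mathfrak p$ lie above a prime $p\ge p_0(K)$, and put $\Omega=K_{\mathfrak p}$. There are a number field $M$ with $K\subset M\subset\Omega$ and a torsion-free group $\mathcal U\subset\mathcal O_M^*$ of rank $k$ such that $\mathcal U\cap K^*=\{1\}$,
$$[M:\mathbb Q]\le\frac{\log p}{4800\rho},\qquad k\ge\frac{\log p}{10^6\rho d},\tag{2}$$
and
$$N_{\mathcal U}(X)\ge(X/\rho)^k\quad\text{for all }X>0.\tag{3}$$
If $d=2$ and $p$ is inert in $K$, then moreover $N_{\Omega/\mathbb Q_p}(u)=1$ for all $u\in\mathcal U$.

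*Proof.* Call the last situation the *inert case*. Put $\Delta_1=7\Delta_0$. We shall fix $\rho\ge\log\Delta_1$ at the end, in terms of absolute constants that do not depend on $\rho$. Let $j$ be maximal with
$$8\cdot2^j\le\frac{\log p}{4800\rho d}.$$
By increasing $p_0(K)$, we may assume that $j$ is large in terms of $K$ and that $p$ is unramified in $K$.

*Step 1: a field $F\subset\mathbb Q_p$.* In the inert case, $D_K$ is a quadratic non-residue modulo $p$. Choose a non-residue $\ell$ which is either $-1$ or a prime divisor of $D_K$.

By Lemma 5, choose $F_0\subset\mathbb Q_p$ of degree $2^j$ with $\operatorname{rd}(F_0)\le\Delta_0$. In the inert case, if $\ell\notin\Sigma\cup\{-1\}$, we also require that $\ell$ split completely in $F_0$.

Adjoin to $F_0$ a root in $\mathbb Q_p$ of $x^2+1$, $x^2+2$ or $x^4-2$, according as $p\equiv1\pmod4$, $p\equiv3\pmod8$ or $p\equiv7\pmod 8$. Call the resulting field $F$, and its degree $f$. Then
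$$2^j\le f\le4\cdot2^j,\qquad \operatorname{rd}(F)\le\Delta_1,\qquad |D_F|<p.$$
At least half of the complex embeddings of $F$ are non-real.

*Step 2: a field $E\subset\Omega$.* Outside the inert case, put $E=F$. In the inert case, we take $E=F(\sqrt x)$, where $x\in F\cap\mathbb Z_p^*$ is a non-square in $\mathbb Q_p$ chosen as follows.

If $\ell\in\Sigma\cup\{-1\}$, take $x=\ell$. Then $\operatorname{rd}(E)\le10\Delta_1$.

Otherwise write $\ell\mathcal O_F=\mathfrak l_1\cdots\mathfrak l_s$, with prime ideals $\mathfrak l_i$ of norm at most $\ell^4$. By Minkowski's bound, the class of $\mathfrak l_1\cdots\mathfrak l_i$ contains an integral ideal $\mathfrak a_i$ of norm at most $|D_F|^{1/2}<p$. Take $\mathfrak a_0=\mathfrak a_s=(1)$. We may choose generators
$$(x_i)=\mathfrak a_{i-1}\mathfrak l_i\mathfrak a_i^{-1}\qquad\text{with}\qquad x_1\cdots x_s=\ell.$$
All the $x_i$ lie in $\mathbb Z_p^*$, and at least one is a non-square. Let $x=x_i$ be such a one. The relative discriminant of $E/F$ divides $4\mathfrak a_{i-1}\mathfrak l_i\mathfrak a_i$. Since $f$ is large in terms of $K$,
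$$|D_E|\le4^f\ell^4|D_F|^3\le16^f|D_F|^3.$$

In all cases, therefore, $\operatorname{rd}(E)\le4\Delta_1^{3/2}$, and $n=[E:\mathbb Q]$ lies between $2^j$ and $8\cdot2^j$. Put $M=EK$. The first inequality in (2) holds.

*Step 3: the group $\mathcal U$.* Put $E_1=E\cap K$. Put $E_2=F$ in the inert case, and $E_2=\mathbb Q$ otherwise. Let $\mathcal V$ be the kernel of
$$(N_{E/E_1},N_{E/E_2}):\mathcal O_E^*\longrightarrow\mathcal O_{E_1}^*\times\mathcal O_{E_2}^*,$$
and let $\mathcal U$ be a complement to the torsion subgroup of $\mathcal V$.

This map has finite cokernel. That is clear if one of the $E_i$ is $\mathbb Q$. Otherwise $E=KF$, with $E_1=K$ and $E_2=F$ linearly disjoint. Each norm then raises the units of its own field to a power, and sends the units of the other field to $\pm1$. Consequently
$$k=\operatorname{rank}\mathcal O_E^*-\operatorname{rank}\mathcal O_{E_1}^*-\operatorname{rank}\mathcal O_{E_2}^*.\tag{4}$$

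Outside the inert case this gives $k\ge n/2-d$. In the inert case, $F$ has at least $n/8$ complex places, each of which splits in $E$, so $k\ge n/8-1$. Thus $k\ge n/10$ in both cases, which proves the second inequality in (2).

If $u\in\mathcal U\cap K^*$, then $u\in E_1$ and $u^{[E:E_1]}=1$, so $u=1$. In the inert case, the non-trivial automorphism of $\Omega/\mathbb Q_p$ induces that of $E/F$. This gives the assertion about local norms.

*Step 4: counting.* If $\|u\|\le X$, then $\|N_{E/E_1}u\|\le nX$ and $\|N_{E/E_2}u\|\le2X$. Take the largest fibre of the norm map on such units, and divide by one of its elements. This gives
$$N_{\mathcal V}(2X)\ge\frac{N_{\mathcal O_E^*}(X)}{N_{\mathcal O_{E_1}^*}(nX)\,N_{\mathcal O_{E_2}^*}(2X)}.$$
Let $X\to\infty$ and use (4). By Lemma 4(1), the torsion subgroup of $\mathcal V$ has order at most $8^n$. Hence
$$c(\mathcal U)\ge\frac{c(\mathcal O_E^*)}{8^n\,2^k\,n^d\,2^n\,c(\mathcal O_{E_1}^*)\,c(\mathcal O_{E_2}^*)}.$$
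We may assume that $n^d\le2^n$. Lemma 4(4) and the bound on $\operatorname{rd}(E)$ then give $c(\mathcal U)\ge C_1^{-n}\ge C_1^{-10k}$, with an absolute $C_1\ge1$ independent of $\rho$. By Lemma 4(3), inequality (3) holds with $\rho=\max(2C_1^{10},\log\Delta_1)$. ∎

## 4. The transcendence argument

In this section $p$ is odd, and $\Omega$ is a finite unramified extension of $\mathbb Q_p$ with ring of integers $\mathcal O$.

The $p$-adic logarithm is a homomorphism $\mathcal O^*\to p\mathcal O$. It restricts to an isomorphism $1+p\mathcal O\to p\mathcal O$ satisfying $v(\log y)=v(y-1)$. For $y\in1+p\mathcal O$ and $z\in\mathbb Z_p$, we write $y^z=\exp(z\log y)$. This fixes the meaning of all roots below.

**Lemma 7.** Let $f(z)=\sum_\nu a_\nu\exp(\lambda_\nu z)$ be a finite sum with $a_\nu\in\mathcal O$ and $\lambda_\nu\in p\mathcal O$. Let $N,t$ be positive integers. Suppose that
$$v(f^{(s)}(l))\ge2Nt\qquad(0\le s<t,\quad l=1,3,\dots,2N-1).$$
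Then $v(f(z))\ge Nt/2$ for all $z\in\mathbb Z_p$.

*Proof.* Replacing $f(z)$ by $f(2z+1)$, we may take the nodes to be $0,1,\dots,N-1$.

The coefficient of $z^n$ in $f$ has valuation at least $n-v(n!)\ge n/2$. Divide termwise by the monic integer polynomial $W(z)=\prod_l(z-l)^t$. This gives $f=Wq+Q$, where $v(q(z))\ge Nt/2$ on $\mathbb Z_p$ and $Q$ is a polynomial of degree less than $Nt$. At the nodes, $Q$ and $f$ have the same derivatives of order less than $t$.

The polynomials
$$e_l(z)=\prod_{l'\ne l}\frac{z-l'}{l-l'}=\pm\binom zl\binom{z-l-1}{N-1-l}$$
map $\mathbb Z_p$ to itself. By Hermite interpolation, $Q=\sum_le_l^tQ_l$, where $Q_l$ is the Taylor polynomial of degree less than $t$ of $Q/e_l^t$ at $l$.

For $s<t$, the coefficient of $(z-l)^s$ has valuation at least $-sN$ in $e_l^{-t}$, and at least $2Nt-sN$ in $Q$. Hence $v(Q_l(z))\ge Nt$ on $\mathbb Z_p$, and the lemma follows. ∎

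**Proposition 8.** Let $M\subset\Omega$ be a number field of degree $D$, and let $\rho\ge1$ satisfy $\log p\ge4800\rho D$. Let $\mathcal U\subset\mathcal O_M^*$ be torsion-free of rank $k\ge1$ and satisfy (3).

Let $\alpha_1,\dots,\alpha_m\in M\cap\mathcal O^*$ be multiplicatively independent modulo $\mathcal U$, and let $A_i,b_i,B,\xi$ be as in Theorem 3. Let $g\ge p$ be an upper bound for the order of the image of $\Gamma=\langle\mathcal U,\alpha_1,\dots,\alpha_m\rangle$ in $(\mathcal O/p\mathcal O)^*$. Put
$$r=k+m,\qquad H=g\,m^mA_1\cdots A_m,\qquad Z=BH^3,\qquad L=\lceil r\log Z\rceil .$$
Then
$$v(\xi-1)\le2^{m+3-k}DL^2H.$$

*Proof.* Let $t=2^J$ be the least power of $2$ with $t\ge4^{-k}DLH$. Since $k<D$, we have $4^k\le p\le H$. Thus
$$DL\le t\le2\cdot4^{-k}DLH.$$
Put
$$\kappa=\frac{\log p}{60D}\ge80\rho,\qquad X=\kappa t,\qquad T=(2r+2)t,\qquad U=2^{r+1}Lt.$$
Suppose that the conclusion fails. Then $v(\xi-1)>2U$.

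**Step 1: coordinates.** We may assume that $b_m\ne0$. Take $s_1,\dots,s_k$ from Lemma 4(2). They satisfy $|s_i(u)|\le p\|u\|$, since $D^28^D\le p$. Each $\gamma\in\Gamma$ is uniquely of the form $u\alpha_1^{\lambda_1}\cdots\alpha_m^{\lambda_m}$ with $u\in\mathcal U$. Define
$$x(\gamma)=\bigl(s_1(u),\dots,s_k(u),\ b_m\lambda_1-b_1\lambda_m,\ \dots,\ b_m\lambda_{m-1}-b_{m-1}\lambda_m\bigr)\in\mathbb Z^{r-1}.$$
We have
$$\log\gamma=\log u+\sum_{i<m}\frac{b_m\lambda_i-b_i\lambda_m}{b_m}\log\alpha_i+\frac{\lambda_m}{b_m}\log\xi .$$
The homomorphism $u\mapsto\log u$ is an $\Omega$-linear combination of the $s_i$. Also $v(b_m)\le\log B\le U$. So there is a linear form $\Lambda$ over $\Omega$, in $r-1$ variables, such that
$$v\bigl(\log\gamma-\Lambda(x(\gamma))\bigr)\ge U\qquad(\gamma\in\Gamma).\tag{5}$$

**Step 2: the auxiliary sum.** Consider the elements of $\Gamma$ with $\|u\|\le X$ and $0\le\lambda_i\le X/(mA_i)$. By (3), some residue class modulo $p\mathcal O$ contains at least
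$$\frac{X^r}{\rho^kH}\ge\frac{80^rt^r}{H}\ge20^rDL\,t^{r-1}$$
of them. Since $r\ge2$,
$$\binom{T+r-1}{r-1}\le\left(\frac{e(T+r-1)}{r-1}\right)^{r-1}\le(20t)^{r-1}.$$
We may therefore choose, within that residue class, a set $\mathcal A$ of exactly $2DL\binom{T+r-1}{r-1}$ such elements.

We record two size estimates. Since $\sum_wd_w\bigl|\log|\alpha_i|_w\bigr|=2h(\alpha_i)$,
$$\sum_wd_w\max_{\gamma,\gamma'\in\mathcal A}\log|\gamma/\gamma'|_w\le2X+\sum_i\frac{2Xh(\alpha_i)}{mA_i}\le4X.\tag{6}$$

For $\gamma\in\mathcal A$, the coordinates of $x(\gamma)$ have modulus at most $2BpX\le LZ\le Z^3$. Let $\mu\in\mathbb Z_{\ge0}^{r-1}$ be a multi-index with $|\mu|\le T$. Using $T\le3rt$ and $|\mathcal A|\le(20t)^r$, we obtain
$$|x(\gamma)^\mu|\le e^{9tL},\qquad|\mathcal A|\le e^{3tL}.\tag{7}$$
Note also that $12tL\le XL$.

Consider the system
$$\sum_{\gamma\in\mathcal A}c_\gamma\,x(\gamma)^\mu\gamma^l=0\qquad(|\mu|\le T,\quad l=1,3,\dots,2L-1).\tag{8}$$
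By (6) and (7), its rows have projective height at most $9tL+8XL$. By (A), it has a non-zero integer solution with $|c_\gamma|\le e^{9XL}$. Fix $\gamma_0\in\mathcal A$ with $c_{\gamma_0}\ne0$.

**Step 3: square roots.** Let
$$G=\{y\in M\cap(1+p\mathcal O):\ y^n\in\Gamma\text{ for some }n\ge1\}.$$
This is a torsion-free subgroup of a group of $S$-units, for some finite $S$. It is therefore free, and its rank is $r$.

If $y\in G$ is the square of an element of $M$, that element is congruent to $\pm1$ modulo $p$, so $y\in G^2$. Thus $G/G^2$ injects into $M^*/M^{*2}$. By Kummer theory,
$$M'=M(y^{1/2}:y\in G)\subset\Omega$$
has degree $2^r$ over $M$, and the square roots of a set of representatives of $G/G^2$ are linearly independent over $M$.

For $0\le j\le J$, put $t_j=t/2^j$ and
$$\mathcal A_j=\{\gamma\in\mathcal A:\gamma/\gamma_0\in G^{2^j}\},\qquad f_{j,\mu}(z)=\sum_{\gamma\in\mathcal A_j}c_\gamma\,x(\gamma)^\mu(\gamma/\gamma_0)^{z/2^j}.$$
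Note that $\mathcal A_0=\mathcal A$, and that $\gamma_0\in\mathcal A_j$ for every $j$.

The value $f_{j,\mu}(z)$ lies in $M$ for $z\in\mathbb Z$, and in $M'$ for $z\in\frac12\mathbb Z$. Estimating at each place by (6) and (7), we get
$$h(f_{j,\mu}(z))\le10XL+\frac{4Xz}{2^j}\qquad\bigl(|\mu|\le T,\quad 0\le z\in\tfrac12\mathbb Z\bigr).\tag{9}$$

**Step 4: extrapolation and descent.** For $0\le i\le r$, let $\mathsf S(j,i)$ be the statement
$$f_{j,\mu}(l)=0\quad\text{for all }|\mu|\le(2r+2-i)t_j\text{ and all odd }l\text{ with }0<l<2^{i+j+1}L.$$
By (8), $\mathsf S(0,0)$ holds. Assume $\mathsf S(j,i)$ with $j<J$. We shall deduce $\mathsf S(j,i+1)$ if $i<r$, and $\mathsf S(j+1,0)$ if $i=r$.

Let $|\mu|\le(2r+1-i)t_j$. For $\gamma\in\mathcal A_j$, put $y_\gamma=(\gamma/\gamma_0)^{1/2^j}\in G$. Put also
$$\Lambda_j(x)=2^{-j}\bigl(\Lambda(x)-\Lambda(x(\gamma_0))\bigr).$$
By (5), $\log y_\gamma\equiv\Lambda_j(x(\gamma))\pmod{p^U}$, and both sides lie in $\mathcal O$. Hence, for integers $l$,
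$$f_{j,\mu}^{(s)}(l)\equiv\sum_{\gamma\in\mathcal A_j}c_\gamma\,x(\gamma)^\mu\Lambda_j(x(\gamma))^s\,y_\gamma^l\pmod{p^U}.$$
For $s<t_j$, the polynomial $x^\mu\Lambda_j(x)^s$ has degree at most $(2r+2-i)t_j$. So the right side is exactly zero for every $l$ occurring in $\mathsf S(j,i)$.

Apply Lemma 7 with $N=2^{i+j}L$ and multiplicity $t_j$. This is permitted because $2Nt_j=2^{i+1}Lt\le U$. We obtain
$$v(f_{j,\mu}(z))\log p\ge2^{i-1}Lt\log p=30\cdot2^iDXL\qquad(z\in\mathbb Z_p).\tag{10}$$

*Suppose that $i<r$.* Let $l$ be odd with $0<l<2^{i+j+2}L$. By (9), the number $f_{j,\mu}(l)\in M$ has height at most $26\cdot2^iXL$. By (1) and (10), it is zero. This proves $\mathsf S(j,i+1)$.

*Suppose that $i=r$.* Let $l$ be odd with $0<l<2^{j+2}L$. By (9), the number $f_{j,\mu}(l/2)\in M'$ has height at most $18XL$. Since $[M':\mathbb Q]=2^rD$, (1) and (10) give
$$\sum_{\gamma\in\mathcal A_j}c_\gamma\,x(\gamma)^\mu y_\gamma^{l/2}=0.$$
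Group the terms according to the class of $y_\gamma$ in $G/G^2$. As $l$ is odd, the linear independence in Step 3 shows that each group sums to zero. The trivial class gives $f_{j+1,\mu}(l)=0$. Since $(r+1)t_j=(2r+2)t_{j+1}$, this proves $\mathsf S(j+1,0)$.

**Step 5: the contradiction.** By induction $\mathsf S(J,0)$ holds. In particular, $f_{J,0}(1)=0$.

Let $\gamma\in\mathcal A_J$ and $y=(\gamma/\gamma_0)^{1/2^J}\in G$. By (6), $h(y)\le4X/t=4\kappa$. If $y\ne1$, then (1) applied to $y-1$ gives
$$\log p\le D(4\kappa+\log2)<60D\kappa=\log p,$$
which is impossible. Hence $\mathcal A_J=\{\gamma_0\}$, and $f_{J,0}(1)=c_{\gamma_0}\ne0$. This contradiction proves the proposition. ∎

### Proof of Theorem 3

For $p<p_0(K)$, the theorem follows from (B) on enlarging $C$. Otherwise we may assume that $p$ is odd and unramified in $K$. Take $M$ and $\mathcal U$ from Proposition 6. Since $\mathcal U\cap K^*=\{1\}$, the $\alpha_i$ are independent modulo $\mathcal U$. Thus Proposition 8 applies with $g=\mathrm N\mathfrak p$.

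Suppose that $d=2$ and that the $\alpha_i$ have norm $1$. If $p$ splits, then $\mathrm N\mathfrak p=p$. If $p$ is inert, then $\Gamma$ reduces into the norm-one subgroup of $\mathbb F_{p^2}^*$, so we may take $g=p+1$.

In all cases $D\le\log p$ and $L\ll_Km^3(\log p)^2\log B$. Therefore
$$\operatorname{ord}_{\mathfrak p}(\xi-1)\ll_K2^mm^{m+6}\,g\,2^{-k}(\log p)^5A_1\cdots A_m(\log B)^2.$$
By (2), we have $2^{-k}(\log p)^5\ll_Kp^{-\delta/d}$ with $\delta=1/(2\cdot10^6\rho)$. ∎

## 5. Proof of Theorem 1

Put $\tau=\delta/2$. We prove Theorem 1 for any $\eta\le\tau/4$. Implied constants may depend on the fixed algebraic numbers involved.

Let $K$ be $\mathbb Q$ or a quadratic field. Let $K^1$ denote $\mathbb Q^*$ in the first case, and the group of elements of norm $1$ in the second. If $\gamma\in K^1$ is a unit at an unramified prime $\mathfrak p$, its order modulo $\mathfrak p$ divides $p-1$ or $p+1$.

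Fix $\theta,\gamma\in K^*$ and a place $w$. For all $n\ge1$ with $\theta\gamma^n\ne1$,
$$\log|\theta\gamma^n-1|_w=n\log^+|\gamma|_w+O(\log2n).\tag{11}$$
This follows from (B) if $|\theta|_w=|\gamma|_w=1$, and is elementary otherwise.

**Lemma 9.** Let $\gamma\in K^1$ not be a root of unity, and let $\zeta\in K$ be a root of unity of order $e$. For all large $n$, there is a prime $\mathfrak p$ above some $p>n^{1+\tau/2}$ such that $\gamma^n\equiv\zeta\pmod{\mathfrak p}$ and $\gamma$ has order $ne$ modulo $\mathfrak p$.

*Proof.* Following Schinzel and [S3], let $\Psi(x)=\prod(x-\epsilon)$, where $\epsilon$ runs over the primitive $ne$-th roots of unity with $\epsilon^n=\zeta$. Inclusion–exclusion gives
$$\Psi(x)=\prod_{s\mid n,\ (s,e)=1}\bigl(x^{n/s}-\zeta^{\bar s}\bigr)^{\mu(s)},\qquad s\bar s\equiv1\pmod e,$$
where $\mu$ is now the Möbius function. Thus $\Psi\in\mathcal O_K[x]$ has degree at least $\varphi(n)$, and it divides both $x^n-\zeta$ and $\Phi_{ne}(x,1)$.

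Let $S$ be the set of rational primes that ramify in $K$ or lie below a prime at which $\gamma$ is not a unit. By (11), at each place $w$ above $S\cup\{\infty\}$,
$$\log|\Psi(\gamma)|_w=(\deg\Psi)\log^+|\gamma|_w+O(2^{\omega(n)}\log2n),$$
where $\omega(n)$ counts the prime divisors of $n$. Since $h(\gamma)>0$, the product formula gives, for large $n$,
$$\sum_{p\notin S}\ \sum_{\mathfrak p\mid p}\operatorname{ord}_{\mathfrak p}\Psi(\gamma)\,\log\mathrm N\mathfrak p\gg\varphi(n).\tag{12}$$
For these primes, Theorem 3 gives
$$0\le\operatorname{ord}_{\mathfrak p}\Psi(\gamma)\le\operatorname{ord}_{\mathfrak p}(\gamma^{ne}-1)\ll p^{1-\tau}(\log n)^2.$$
So the primes $p\mid ne$ contribute $O(n^{1-\tau}(\log n)^3)$ to (12).

At every other contributing prime, $\gamma^n\equiv\zeta$ and $\gamma$ has order $ne$. In particular $p\equiv\pm1\pmod n$. Those with $p\le Y=n^{1+\tau/2}$ therefore contribute
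$$\ll\frac Yn\,Y^{1-\tau}(\log n)^3=n^{1-\tau^2/2}(\log n)^3.$$
Both contributions are $o(\varphi(n))$, so some contributing prime not dividing $ne$ exceeds $Y$. ∎

**Part 1.** Put $\gamma=\alpha/\beta$ and $K=\mathbb Q(\gamma)$. Since $\gamma+\gamma^{-1}\in\mathbb Q$, we have $\gamma\in K^1$. Apply Lemma 9 with $\zeta=1$. As $\beta$ is an algebraic integer, the resulting prime $p$ divides the non-zero integer $\Phi_n(\alpha,\beta)=\beta^{\varphi(n)}\Phi_n(\gamma,1)$.

For the remaining parts, put $K=\mathbb Q(\alpha)$, $\gamma=\alpha/\beta$ and $\theta=-a/b$. If $K$ is quadratic, then $\alpha,\beta$ are conjugate, and so are $a,b$. Thus $\gamma,\theta\in K^1$ in all cases, and
$$u_n=-b\beta^n(\theta\gamma^n-1).$$
Let $S$ be a finite set of primes containing $2$, the ramified primes, and all primes below a place at which one of $a,b,\alpha,\beta$ is not a unit. Then
$$\operatorname{ord}_pu_n=\operatorname{ord}_{\mathfrak p}(\theta\gamma^n-1)\qquad(p\notin S,\ \mathfrak p\mid p).$$

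**Part 2.** Here the group $\langle\theta,\gamma\rangle\subset K^1$ has rank one. Write $\gamma=\zeta_1\lambda^s$ and $\theta=\zeta_2\lambda^{s'}$, where $\lambda\in K^1$ is not a root of unity, $s\ge1$, and $\zeta_1,\zeta_2\in K$ are roots of unity.

Apply Lemma 9 to $\lambda$, with exponent $sn+s'$ and with $\zeta=\zeta_1^{-n}\zeta_2^{-1}$. Only finitely many $\zeta$ occur. For large $n$ we obtain a prime $p>(n/2)^{1+\tau/2}$ dividing $u_n\ne0$. This proves part 2.

We may now assume that $\theta$ and $\gamma$ are multiplicatively independent. By (11) and the product formula, for large $n$,
$$\sum_{p\notin S}\operatorname{ord}_pu_n\,\log p=nh(\gamma)+O(\log n)\gg n.\tag{13}$$
By Theorem 3,
$$\operatorname{ord}_pu_n\ll p^{1-\tau}(\log n)^2\qquad(p\notin S).\tag{14}$$

**Part 3.** Together, (13) and (14) give $n\ll P(u_n)^{2-\tau}(\log n)^2$. This suffices, since $1/(2-\tau)>1/2+\tau/4$.

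**Part 4.** As in [S3], we treat separately the term most divisible by each prime. Let $N$ be a large integer, put $Y=(2N)^{1+\tau/4}$, and let $\mathcal E$ be the set of $n\in(N,2N]$ with $P(u_n)\le Y$. All sums over $p$ below are restricted to $p\le Y$ with $p\notin S$. By (13),
$$N|\mathcal E|\ll\sum_p\log p\sum_{N<n\le2N}\operatorname{ord}_pu_n.\tag{15}$$

For each $p$, fix $\mathfrak p\mid p$. Let $o_p$ be the order of $\gamma$ modulo $\mathfrak p$, and put $e_p=\operatorname{ord}_{\mathfrak p}(\gamma^{o_p}-1)$. Choose $n_p\in(N,2N]$ maximizing $\operatorname{ord}_pu_n$. For every other $n$ in this interval,
$$\operatorname{ord}_pu_n\le\operatorname{ord}_{\mathfrak p}(\gamma^{|n-n_p|}-1).$$
The right side vanishes unless $o_p\mid n-n_p$. Moreover $\operatorname{ord}_{\mathfrak p}(\gamma^{io_p}-1)=e_p+\operatorname{ord}_pi$. Hence (14) gives
$$\sum_{N<n\le2N}\operatorname{ord}_pu_n\ll p^{1-\tau}(\log N)^2+\frac{Ne_p}{o_p}.\tag{16}$$

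For each $s\ge1$,
$$\sum_{p:\,o_p=s}e_p\log p\ll\min\left(s,\ \frac{Y^{2-\tau}(\log Y)^3}{s}\right).$$
The first bound holds because $h(\gamma^s-1)\ll s$. The second holds because $p\equiv\pm1\pmod s$ and, by Theorem 3, $e_p\ll p^{1-\tau}(\log p)^2$. Dividing by $s$ and summing, we find that
$$\sum_p\frac{e_p\log p}{o_p}\ll Y^{1-\tau/2}(\log Y)^{3/2}.$$
Now (15) and (16) give
$$|\mathcal E|\ll N^{-1}Y^{2-\tau}(\log N)^2+Y^{1-\tau/2}(\log N)^{3/2}\ll N^{1-\tau/4}.$$
Summing over dyadic intervals completes the proof of Theorem 1. ∎

## 6. Proof of Theorem 2

We combine Theorem 3 with the argument of [SY]. We may assume that $a<b$, so $c\ge3$. Let $q_1,\dots,q_m$ be the primes dividing $abc$, and put $A_i=\max(1,\log q_i)$ and $B=3\log c$.

We have $m\ll\log R/\log\log R$. By the inequality of arithmetic and geometric means, $A_1\cdots A_m\le(2\log R/m)^m$. So, for every fixed $C$ and every $\varepsilon>0$,
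$$C^mA_1\cdots A_m\ll_{C,\varepsilon}R^\varepsilon.\tag{17}$$

According as $p$ divides $a$, $b$ or $c$, take $\xi=c/b$, $c/a$ or $(a/b)^2$. In each case $\operatorname{ord}_p(abc)\le\operatorname{ord}_p(\xi-1)$. Also $\xi\ne1$ is a product of powers of the primes $q_i\ne p$, with exponents at most $B$ in modulus. Theorem 3, (B) and (17) give
$$\operatorname{ord}_p(abc)\ll_\varepsilon R^\varepsilon\,\psi(p)(\log B)^2,\qquad\text{where }\psi(x)=\min(x,\ m^mx^{1-\delta}).$$
Multiply by $\log p$ and sum over the prime divisors of $n\in\{a,b,c\}$. Since $\psi$ is increasing,
$$\log n\ll_\varepsilon R^{2\varepsilon}\,\psi(P(n))(\log B)^2.$$

Now $\log(c/b)\le\log2$. The archimedean bound in (B), applied to $|b/c-1|=a/c$, gives $\log(c/a)\ll_\varepsilon R^\varepsilon\log B$. Therefore, with $p'=\min(P(a),P(b),P(c))$,
$$\log c\ll_\varepsilon R^{2\varepsilon}\,\psi(p')(\log B)^2.\tag{18}$$

If $a=1$, then $\psi(p')=1$. Otherwise $P(a),P(b),P(c)$ are distinct primes, so $R\ge(p')^3(m-3)!$. Hence
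$$m^m\le e^mm^3(m-3)!\ll_\varepsilon R^{1+\varepsilon}(p')^{-3},$$
and so
$$\psi(p')\ll_\varepsilon R^\varepsilon\min\bigl(p',\ R\,(p')^{-2-\delta}\bigr)\le R^{1/(3+\delta)+\varepsilon}.$$

In either case, (18) yields
$$\frac{\log c}{(\log(3\log c))^2}\ll_\varepsilon R^{1/(3+\delta)+3\varepsilon}.$$
Since $1/(3+\delta)<1/3-\delta/12$, Theorem 2 follows with $\eta=\delta/20$. ∎
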